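\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{define}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{obs}{Observation}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\p}{\partial}

\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\inj}{inj}

\begin{document}
\title{Spectral flow, Morse index, and the sharp constant in Korevaar's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Korevaar's theorem bounds the $k$th Laplace eigenvalue of a closed surface of unit area by a multiple of $k$. On the sphere and the projective plane the asymptotically best multiple is known to be $8\pi$. In this paper we show that it is $8\pi$ on every closed surface, orientable or not, and in every conformal class. The error is at most $C(\sqrt{\gamma k}+\gamma)$, where $\gamma$ is the Euler genus and $C$ is an absolute constant. The proof uses two spectral flows along which an eigenvalue is held fixed. The first places a delta function potential on a nodal line, and the second concentrates the potential at the minima of a stream function.
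\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a closed, connected Riemannian surface, and let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of its Laplacian. We write $\gamma=2-\chi(\Sigma)$ for the Euler genus, which is twice the number of handles if $\Sigma$ is orientable and the number of crosscaps if it is not. The isoperimetric problem for the $k$th eigenvalue is to determine
\[
	\Lambda_k(\Sigma,[g])=\sup_{g'\in[g]}\lambda_k(g')\Area(g'),\qquad
	\Lambda_k(\Sigma)=\sup_{g'}\lambda_k(g')\Area(g'),
\]
where the first supremum is over a conformal class and the second is over all metrics.

For $k=1$ the first bounds are due to Hersch \cite{H70} and to Yang and Yau \cite{YY80}. Answering a question of Yau, Korevaar \cite{K93} proved that $\Lambda_k(\Sigma)\leq C(\gamma+1)k$; see also \cite{GNY04}. Hassannezhad \cite{H11} improved this to $Ak+B\gamma$, with large universal constants $A$ and $B$. In the opposite direction, Colbois and El Soufi \cite{CE03} showed that
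\begin{align}\label{eq:lower}
	\Lambda_k(\Sigma,[g])\geq 8\pi k
\end{align}
for every conformal class, by attaching round spheres to $\Sigma$.

The true growth rate has been found for two surfaces. Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP21} proved that $\Lambda_k(S^2)=8\pi k$, and Karpukhin \cite{K21} proved that $\Lambda_k(\bbR P^2)=8\pi k+4\pi$. Both proofs rest on the special structure of harmonic two-spheres. For an orientable surface with $p$ handles, passing to a branched cover gives $\Lambda_k\leq 8\pi k\lfloor (p+3)/2\rfloor$ \cite{KNPP21}, which on the torus is already twice the lower bound \eqref{eq:lower}. On the basis of numerical evidence, Kao, Lai and Osting \cite{KLO17} conjectured that
\begin{align}\label{eq:KLO}
	\Lambda_k(T^2)=8\pi (k-1)+\frac{8\pi^2}{\sqrt3}.
\end{align}
To our knowledge, the leading term has not been established for the torus, or for any other surface with $\gamma\geq2$. This leaves a basic question: {\it does the topology or the conformal class of a surface affect the rate at which $\Lambda_k$ grows with $k$?}

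The main result of this paper, Theorem \ref{thm:main} in Section \ref{sec:surfaces}, shows that neither does. There is an absolute constant $C$ such that
\begin{align}\label{eq:main}
	\sqrt{\lambda_k(g)\Area(g)}\leq\sqrt{8\pi k}+C\sqrt{\gamma}
\end{align}
for every closed surface, every metric and every $k$. Together with \eqref{eq:lower}, this answers the question.

\begin{obs}\label{obs:limit}
For every closed surface and every conformal class,
\[
	\lim_{k\to\infty}\frac{\Lambda_k(\Sigma,[g])}{k}=\lim_{k\to\infty}\frac{\Lambda_k(\Sigma)}{k}=8\pi.
\]
\end{obs}

In particular, Hassannezhad's inequality holds for any $A>8\pi$, with a suitable $B$, and fails for any $A<8\pi$.

The genus may also be allowed to grow with $k$. Consider $k$ disjoint surfaces, each scaled to have $\lambda_1=1$. An equilateral torus then has area $8\pi^2/\sqrt3$, a round projective plane has area $12\pi$, and a round sphere has area $8\pi$. Using as many tori or projective planes as the topology of $\Sigma$ permits, and joining the pieces by small necks in the usual way (cf.\ \cite{CE03}), one finds $\Lambda_k(\Sigma)\geq 8\pi k+10\min(\gamma,k)$. Thus \eqref{eq:main} gives the constant $8\pi$ in the largest possible range.

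\begin{obs}\label{obs:range}
Along a sequence of pairs $(\Sigma,k)$, we have $\Lambda_k(\Sigma)/k\to8\pi$ if and only if $\gamma/k\to0$.
\end{obs}

We do not prove that the error term is bounded in $k$, as \eqref{eq:KLO} predicts for the torus. Appendix \ref{app:torus} gives an explicit error term in that case.

Our starting point is the spectral flow of Berkolaiko, Cox and Marzuola \cite{BCM19}. They add a delta function potential on the nodal set of an eigenfunction. The corresponding eigenvalue does not move, and in the limit of infinite coupling the operator decouples, so that the eigenvalues below it can be counted. We use this idea twice. In Section \ref{sec:flow} we run their flow with the opposite sign of the coupling, and stop when a second eigenvalue arrives at the fixed one. In Section \ref{sec:sphere} we use the resulting pair of eigenfunctions to build a second flow, which fixes the multiplicity of the eigenvalue and again decouples in the limit. The part that splits off accounts for at least one negative eigenvalue for every $8\pi$ in the integral of the potential. By induction, the number of negative eigenvalues on the sphere satisfies
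\begin{align}\label{eq:sphere}
	\Mor(-\Delta-V)\geq\frac1{8\pi}\int_{S^2}V
\end{align}
for singular potentials of arbitrary sign. In Section \ref{sec:surfaces} we cut a general surface into planar pieces. The cutoff functions produce potentials that are singular and change sign, which is why \eqref{eq:sphere} is needed in this generality.

For $V\geq0$, inequality \eqref{eq:sphere} is the theorem of \cite{KNPP21}. A reduction from sign-changing to nonnegative potentials was found by Grigor'yan, Nadirashvili and Sire \cite{GNS16}. We therefore do not claim the statement \eqref{eq:sphere} as new, although our proof is different and uses neither extremal metrics nor harmonic maps. The second flow consists of double Moutard transformations, which Taimanov and Tsarev \cite{TT07} used to construct potentials with a multidimensional kernel. Stream functions of pairs of eigenfunctions are central to the recent work of Chen, Long and Zhang \cite{CLZ26a,CLZ26b} on sharp multiplicity bounds, and Lemmas \ref{lem:moutard}--\ref{lem:limit} should be compared with their arguments. The model operator in Lemma \ref{lem:limit} appears in \cite{MR91}, and averaging over the position of a cut is familiar from separator theorems \cite{LT79}.

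\section{The spectral flow}\label{sec:flow}

We begin with a class of potentials that is preserved by all of our constructions. In this section $\Sigma$ is any closed, connected surface.

\begin{define}
A \emph{potential} is a real distribution $V\in W^{-1,r}(\Sigma)$ for some $r\in(2,\infty)$, that is, a bounded linear functional on $W^{1,r'}(\Sigma)$, where $1/r+1/r'=1$. Its \emph{mass} is $m(V)=\langle V,1\rangle$.
\end{define}

Bounded functions are potentials, as is $\Delta f$ for $f\in W^{1,r}$. By the trace theorem, so is the arc length measure $\delta_\Gamma$ on a compact $C^1$ arc $\Gamma$. We associate to $V$ the bilinear form
\begin{align}
	Q_V(u,v)=\int_\Sigma\nabla u\cdot\nabla v-\langle V,uv\rangle
\end{align}
on $H^1(\Sigma)$, and abbreviate $Q_V(u)=Q_V(u,u)$. If $1/s=1/r'-1/2$, then
\[
	\|uv\|_{W^{1,r'}}\leq C\big(\|u\|_{H^1}\|v\|_{L^s}+\|u\|_{L^s}\|v\|_{H^1}\big),
\]
and $H^1$ embeds compactly in $L^s$. Hence $Q_V$ defines a selfadjoint operator $L_V=-\Delta-V$ with compact resolvent. By the min-max principle, its eigenvalues $\lambda_0(V)\leq\lambda_1(V)\leq\cdots$ depend continuously on $V\in W^{-1,r}$. We write $\Mor(V)$ for the number of negative eigenvalues and $\nul(V)$ for the dimension of the kernel.

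The first lemma says that, after division by a positive solution, elements of the kernel behave locally as they do for smooth potentials.

\begin{lemma}\label{lem:local}
Let $V\in W^{-1,r}$, set $\alpha=1-2/r$, and let $z$ be a conformal coordinate centered at $x\in\Sigma$. Near $x$ there is a positive solution $h\in W^{1,r}$ of $\Delta h+Vh=0$ with $h(x)=1$. If $0\neq u\in\ker L_V$, then $w=u/h$ is of class $C^{1,\alpha}$, and there is a nonzero homogeneous harmonic polynomial $P$, of some degree $n\geq0$, such that
\begin{align}\label{eq:expansion}
	w=P+O(|z|^{n+\alpha}),\qquad \nabla w=\nabla P+O(|z|^{n-1+\alpha}).
\end{align}
In particular, $u\in W^{1,r}(\Sigma)$.
\end{lemma}

\begin{proof}
Locally $V=\dv F$ with $F\in L^r$. When the disc $\{|z|<\rho\}$ is rescaled to unit size, $F$ is replaced by a vector field whose $L^r$ norm is $O(\rho^\alpha)$. Functions in $W^{1,r}$ are multipliers on both $W^{1,r'}$ and $H^1$, and $\Delta\colon W^{1,r}_0\to W^{-1,r}$ is an isomorphism on the disc. For small $\rho$ we can therefore solve $-\Delta h_1=V(1+h_1)$ by a Neumann series, with $h_1$ small in $W_0^{1,r}\subset C^\alpha$. We take $h$ to be the appropriate multiple of $1+h_1$.

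If $w,f\in H^1$ and $f$ has compact support in the disc, then
\begin{align}\label{eq:ground}
	Q_V(hw,hf)=\int h^2\,\nabla w\cdot\nabla f,
\end{align}
because the two sides differ by $Q_V(h,hwf)=0$. Thus $w=u/h$ is a weak solution of $\dv(h^2\nabla w)=0$. Since $h\in C^\alpha$, the Schauder estimates \cite[\S8.11]{GT01} give $w\in C^{1,\alpha}$. The continuous function $\omega=\p_zw$ then satisfies
\[
	\p_{\bar z}\omega=-\frac{\p_{\bar z}h}{h}\,\omega-\frac{\p_zh}{h}\,\bar\omega,
\]
where the coefficients are in $L^r$. By the similarity principle \cite[Ch.~III]{V62}, any solution of such an equation has the form $\omega=e^{\theta}H$, with $\theta\in C^\alpha$ and $H$ holomorphic.

It follows that \eqref{eq:expansion} holds unless $u$ vanishes identically near $x$. The set of points where this last alternative occurs is open. It is also closed, since \eqref{eq:expansion} implies that either $w(x)\neq0$ or $\nabla w\neq0$ on a punctured neighborhood of $x$. As $u\neq0$, this set is empty.
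\end{proof}

We now use the flow of \cite{BCM19} to create a multiple eigenvalue without changing the Morse index or losing any mass.

\begin{lemma}\label{lem:delta}
If $\Mor(V)=k\geq1$, there is a potential $V'$ with
\[
	\Mor(V')=k,\qquad\nul(V')\geq2,\qquad m(V')\geq m(V).
\]
\end{lemma}

\begin{proof}
Adding the constant $\lambda_k(V)\geq0$ to $V$, we may assume that $\lambda_{k-1}(V)<0=\lambda_k(V)$. If $\lambda_{k+1}(V)=0$ we are done, so suppose that the kernel is spanned by a single function $\phi$.

If $\phi$ had no zeros, we could use \eqref{eq:ground} on all of $\Sigma$, with $h=\pm\phi$, to conclude that $Q_V\geq0$. This is impossible since $k\geq1$, so $\phi(x)=0$ for some $x$. By Lemma \ref{lem:local}, the function $\phi/h$ changes sign in every punctured disc about $x$, and has no critical points in a small one. The nodal set of $\phi$ therefore contains a compact $C^1$ arc $\Gamma$.

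Consider the potentials $V+\sigma\delta_\Gamma$ for $\sigma\geq0$. Their eigenvalues $\lambda_j(\sigma)$ are continuous and nonincreasing, and $\phi$ belongs to the kernel for every $\sigma$. Testing the form on $k+2$ smooth functions whose restrictions to $\Gamma$ are linearly independent, we see that $\lambda_{k+1}(\sigma)<0$ for large $\sigma$. Let $\sigma_*$ be the first zero of $\lambda_{k+1}(\sigma)$. For $\sigma<\sigma_*$ we have $\lambda_{k-1}(\sigma)<0<\lambda_{k+1}(\sigma)$, and zero is an eigenvalue, so $\lambda_k(\sigma)=0$. Hence
\[
	\lambda_{k-1}(\sigma_*)<0=\lambda_k(\sigma_*)=\lambda_{k+1}(\sigma_*),
\]
and $V'=V+\sigma_*\delta_\Gamma$ has the required properties.
\end{proof}

\section{The sphere}\label{sec:sphere}

We now take $\Sigma=S^2$, with an arbitrary smooth metric, and let $J$ denote rotation by $\pi/2$ in the tangent planes. If $u,v\in\ker L_V$, the vector field $v\nabla u-u\nabla v$ is divergence free. It is also H\"older continuous, since in the notation of Lemma \ref{lem:local} it equals $h^2\big((v/h)\nabla(u/h)-(u/h)\nabla(v/h)\big)$. Because the sphere is simply connected, we can make the following definition.

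\begin{define}
A \emph{stream function} for the pair $(u,v)$ is a function $t\in C^{1,\alpha}(S^2)$ such that
\[
	\nabla t=J(v\nabla u-u\nabla v).
\]
\end{define}

It is unique up to an additive constant, and it satisfies
\begin{align}\label{eq:laplacet}
	\Delta t=\nabla v\cdot J\nabla u-\nabla u\cdot J\nabla v\in L^{r/2}.
\end{align}
The next lemma is Moutard's classical transformation, applied twice. We include the computation because our potentials are not smooth.

\begin{lemma}\label{lem:moutard}
Let $\tau$ be a positive stream function for a pair $u_1,u_2\in\ker L_V$, and set $\widetilde V=V+2\Delta\log\tau$. Then $\nul(\widetilde V)=\nul(V)$.
\end{lemma}

\begin{proof}
Given $v\in\ker L_V$, choose stream functions $t_1$ for $(u_1,v)$ and $t_2$ for $(u_2,v)$. Define
\[
	a=\frac{t_2}{\tau},\qquad b=-\frac{t_1}{\tau},\qquad
	\tilde v=v+au_1+bu_2,\qquad G=\nabla v+a\nabla u_1+b\nabla u_2,
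\]
and write $\ell=\log\tau$. Here $a,b,\ell\in C^1$ and $u_1,u_2,v\in W^{1,r}$, so the product rule applies in each of the computations below. From the definition of a stream function we obtain
\begin{align}\label{eq:ab}
	\tau\nabla a=J(\tilde v\nabla u_2-u_2G),\qquad \tau\nabla b=-J(\tilde v\nabla u_1-u_1G),
\end{align}
and therefore
\begin{align}\label{eq:gradv}
	\nabla\tilde v=G+u_1\nabla a+u_2\nabla b=G-\tilde v\nabla\ell.
\end{align}
Using \eqref{eq:ab} and \eqref{eq:laplacet}, we also find that
\[
	\dv G=-V\tilde v+\nabla a\cdot\nabla u_1+\nabla b\cdot\nabla u_2
	=-V\tilde v-\tilde v\,\frac{\Delta\tau}{\tau}+G\cdot\nabla\ell.
\]
Taking the divergence of \eqref{eq:gradv} now gives
\[
	\Delta\tilde v=-V\tilde v-\tilde v\,\frac{\Delta\tau}{\tau}+\tilde v|\nabla\ell|^2-\tilde v\Delta\ell=-(V+2\Delta\ell)\tilde v,
\]
and so $\tilde v\in\ker L_{\widetilde V}$.

The triples $(v,t_1,t_2)$ form a vector space of dimension $\nul(V)+2$, and $\tilde v$ depends linearly on the triple. If $\tilde v=0$, then $G=0$ by \eqref{eq:gradv}, so $a$ and $b$ are constant by \eqref{eq:ab}. These two constants determine the triple. Hence $\nul(\widetilde V)\geq\nul(V)$.

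Choosing $v=0$ and constant $t_1,t_2$, we see that $u_1/\tau$ and $u_2/\tau$ belong to $\ker L_{\widetilde V}$. The pair $(u_2/\tau,u_1/\tau)$ has the positive stream function $1/\tau$, and the corresponding transformation takes $\widetilde V$ back to $V$. This gives the reverse inequality.
\end{proof}

To follow this transformation as $\min\tau$ decreases to zero, we need the shape of a stream function near its minima.

\begin{lemma}\label{lem:min}
Let $t$ be a stream function for linearly independent $u_1,u_2\in\ker L_V$. If $t$ has a local minimum at $x$, then there are an integer $n\geq1$ and a number $c>0$ such that
\begin{align}\label{eq:min}
	t-t(x)=c|z|^{2n}+O(|z|^{2n+\alpha}),\qquad \nabla t=c\nabla|z|^{2n}+O(|z|^{2n-1+\alpha}).
\end{align}
\end{lemma}

\begin{proof}
Let $P_1$ and $P_2$, of degrees $n_1$ and $n_2$, be the polynomials that Lemma \ref{lem:local} assigns to $u_1$ and $u_2$. If they are proportional, we subtract a multiple of $u_1$ from $u_2$ to raise $n_2$, which does not change $t$. We may thus assume that $P_1$ and $P_2$ are linearly independent.

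Let $t_0$ be the homogeneous polynomial of degree $d=n_1+n_2\geq1$ with $\nabla t_0=J(P_2\nabla P_1-P_1\nabla P_2)$. It is nonzero because $P_1/P_2$ is not constant. By \eqref{eq:expansion},
\[
	\nabla t=\nabla t_0+O(|z|^{d-1+\alpha}),\qquad t-t(x)=t_0+O(|z|^{d+\alpha}),
\]
so $t_0\geq0$. In polar coordinates, Euler's identity gives
\[
	d\cdot t_0=P_1\,\p_\theta P_2-P_2\,\p_\theta P_1.
\]
If $n_1\neq n_2$, the right-hand side has mean zero on every circle about the origin, which is impossible. Hence $n_1=n_2=n$, and the right-hand side is a constant multiple of $|z|^{2n}$.
\end{proof}

Now fix linearly independent $u_1,u_2\in\ker L_V$, and normalize their stream function so that $\min t=0$. By Lemma \ref{lem:min} the nonempty set $Z=\{t=0\}$ is finite, and each $x\in Z$ has an order $n_x\geq1$. Our second flow is
\begin{align}\label{eq:flow}
	V_\sigma=V+2\Delta\log(1+\sigma t),\qquad 0\leq\sigma<\infty.
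\end{align}
We define its endpoint by removing the point masses that form on $Z$:
\[
	V_\infty=V+2\Delta\log t-8\pi\sum_{x\in Z}n_x\delta_x.
\]

\begin{lemma}\label{lem:limit}
The distribution $V_\infty$ is a potential, and
\[
	m(V_\infty)=m(V)-8\pi\sum_{x\in Z}n_x,\qquad
	\Mor(V_\infty)\leq\Mor(V)-\sum_{x\in Z}(2n_x-1).
\]
\end{lemma}

\begin{proof}
Near $x\in Z$, with $n=n_x$, we have $V_\infty=V+2\Delta\log(t/|z|^{2n})$. By \eqref{eq:min} the gradient of $\log(t/|z|^{2n})$ is $O(|z|^{\alpha-1})$, and so lies in $L^{r_1}$ for $2<r_1<r$. Thus $V_\infty\in W^{-1,r_1}$. The formula for the mass holds because $\Delta\log t$ annihilates constants.

Applying Lemma \ref{lem:moutard} with $\tau=t+1/\sigma$, we see that $\nul(V_\sigma)$ is independent of $\sigma$. The eigenvalues are continuous, so none of them can reach or leave zero, and
\begin{align}\label{eq:constant}
	\Mor(V_\sigma)=\Mor(V),\qquad 0\leq\sigma<\infty.
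\end{align}
It remains to find enough negative directions for $Q_{V_\sigma}$ when $\sigma$ is large.

Since $C_c^\infty(S^2\setminus Z)$ is dense in $H^1(S^2)$, it contains a subspace $E_0$ of dimension $\Mor(V_\infty)$ on which $Q_{V_\infty}$ is negative definite. For $f\in E_0$ we have
\[
	Q_{V_\sigma}(f)-Q_{V_\infty}(f)=-2\int\log\Big(1+\frac1{\sigma t}\Big)\Delta(f^2)\longrightarrow0,
\]
so $Q_{V_\sigma}$ is negative definite on $E_0$ for large $\sigma$.

Next fix $x\in Z$, and rescale by $z=\rho\zeta$, where $c\sigma\rho^{2n}=1$. By \eqref{eq:min}, $\sigma t\to|\zeta|^{2n}$ locally uniformly in $\zeta$. Given $f\in C_c^\infty(\bbR^2)$, let $f_\rho(z)=f(z/\rho)$. Then $\|f_\rho^2\|_{W^{1,r'}}\to0$, hence $\langle V,f_\rho^2\rangle\to0$, and
\[
	Q_{V_\sigma}(f_\rho)\longrightarrow\int_{\bbR^2}\Big[|\nabla f|^2-2f^2\,\Delta\log(1+|\zeta|^{2n})\Big].
\]
In the coordinates $\zeta=e^{y+i\theta}$, the limit is the quadratic form of
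\[
	-\p_y^2-\p_\theta^2-2n^2\sech^2(ny)
\]
on the cylinder. This operator has the eigenfunctions $\sech(ny)\cos j\theta$ and $\sech(ny)\sin j\theta$, with eigenvalue $j^2-n^2$. Those with $0\leq j<n$ span a negative subspace of dimension $2n-1$, and this subspace remains negative after being cut off for large $|y|$.

For large $\sigma$ we thus obtain a negative subspace $E_x$ for $Q_{V_\sigma}$, of dimension $2n_x-1$, supported in an arbitrarily small neighborhood of $x$. The spaces $E_0$ and $E_x$, $x\in Z$, then have disjoint supports, so $Q_{V_\sigma}$ is negative definite on their direct sum. The result follows from \eqref{eq:constant}.
\end{proof}

Alternating the two flows, we can now verify \eqref{eq:sphere}.

\begin{theorem}\label{thm:sphere}
For any metric on $S^2$ and any potential $V$, we have $m(V)\leq8\pi\Mor(V)$.
\end{theorem}

\begin{proof}
We use induction on $k=\Mor(V)$. If $k=0$, then $m(V)=-Q_V(1)\leq0$. If $k\geq1$, Lemma \ref{lem:delta} allows us to assume that $\nul(V)\geq2$, so that Lemma \ref{lem:limit} applies. Setting $\nu=\sum n_x\geq1$, we have $\Mor(V_\infty)\leq k-\nu$, and hence
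\[
	m(V)=m(V_\infty)+8\pi\nu\leq8\pi(k-\nu)+8\pi\nu=8\pi k.\qedhere
\]
\end{proof}

\section{Closed surfaces}\label{sec:surfaces}

We return to an arbitrary closed, connected surface. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $(\Sigma,g)$ have Euler genus $\gamma$, and let $V$ be a potential that is a finite signed measure, with positive part $V_+$. Then
\begin{align}\label{eq:mainV}
	8\pi\Mor(V)\geq m(V)-C\sqrt{\gamma\,V_+(\Sigma)}.
\end{align}
In particular, the eigenvalues of the Laplacian satisfy
\[
	\sqrt{\lambda_k(g)\Area(g)}\leq\sqrt{8\pi k}+C\sqrt\gamma
\]
for every $k\geq1$.
\end{theorem}

When $\gamma>0$ the flow \eqref{eq:flow} is not available, since stream functions may be multivalued. We therefore localize to pieces of $\Sigma$ that fit inside a sphere.

\begin{define}
An open subset of $\Sigma$ is \emph{planar} if each of its components is diffeomorphic to an open subset of $S^2$.
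\end{define}

\begin{lemma}\label{lem:localize}
If $\eta\colon\Sigma\to[0,1]$ is Lipschitz and $\{\eta>0\}$ is planar, then every potential $V$ satisfies
\[
	\langle V,\eta^2\rangle-\int_\Sigma|\nabla\eta|^2\leq8\pi\Mor(V).
\]
\end{lemma}

\begin{proof}
The functions $\max(\eta-\epsilon,0)$ converge to $\eta$ in $H^1$. We may therefore assume that $\eta$ is a finite sum of Lipschitz functions $\eta_j\colon\Sigma\to[0,1]$, compactly supported in disjoint open sets $U_j$, where each $U_j$ is identified with an open subset of $S^2$. For each $j$, choose a smooth metric on $S^2$ that agrees with $g$ near the support of $\eta_j$, and define $W_j$ on $S^2$ by
\[
	\langle W_j,f\rangle=\langle V,\eta_j^2f\rangle-\int\nabla\eta_j\cdot\nabla(\eta_jf).
\]
Since $\eta_j$ is Lipschitz, $W_j$ is a potential. Its mass is $-Q_V(\eta_j)$. For $w\in H^1(S^2)$ we have
\[
	Q_V(\eta_jw)=\int\eta_j^2|\nabla w|^2-\langle W_j,w^2\rangle\leq Q_{W_j}(w),
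\]
because $\eta_j\leq1$. Multiplication by $\eta_j$ thus maps any negative subspace for $Q_{W_j}$ injectively onto a negative subspace for $Q_V$, supported in $U_j$. It follows that $\sum_j\Mor(W_j)\leq\Mor(V)$. By Theorem \ref{thm:sphere},
\[
	-Q_V(\eta)=\sum_jm(W_j)\leq8\pi\sum_j\Mor(W_j)\leq8\pi\Mor(V).\qedhere
\]
\end{proof}

The cutoff functions will be built from the following family of discs. The point is that the constant does not depend on the conformal class, even when the class degenerates.

\begin{lemma}\label{lem:discs}
There is an absolute constant $N$ such that any $(\Sigma,g)$ with $\gamma\geq1$ contains at most $N\gamma$ open discs $D_j$, with conformal coordinates $z_j$ mapping $D_j$ onto $\{|z|<3\}$, for which
\begin{enumerate}
\item each point of $\Sigma$ lies in at most $N$ of the $D_j$;
\item the smaller discs $\{|z_j|<1\}$ cover a compact set $K$ whose complement is planar.
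\end{enumerate}
\end{lemma}

\begin{proof}
The statement is conformally invariant, so by uniformization we may assume that the curvature is $1$, $0$ or $-1$. In the flat case we scale the metric so that the shortest closed geodesic has length $1$. The injectivity radius $\inj(x)$ is half the length of the shortest noncontractible loop through $x$, so $\rho(x)=\min(1,\inj(x))$ is $1$-Lipschitz.

We first find a compact set $K$, with planar complement, such that any family of disjoint balls $B(x,\rho(x)/100)$ centered in $K$ has $O(\gamma)$ members.

On the projective plane we take $K=\Sigma$. On a flat torus we take a closed geodesic of length $1$. A flat Klein bottle is the quotient of the plane by the maps $(x,y)\mapsto(x+a,-y)$ and $(x,y)\mapsto(x,y+b)$, with $\min(a,b)=1$. Here we take the geodesic $\{x=0\}$ if $b=1$, and otherwise the two geodesics $\{y=0\}$ and $\{y=b/2\}$. In the flat cases $\Sigma\setminus K$ is an annulus, $K$ has length at most $2$, and $\rho\geq1/2$, so the number of balls is bounded.

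In the hyperbolic case we use the thick-thin decomposition \cite[Ch.~12]{R06}. There is a universal $\epsilon_0\in(0,1)$ such that each component of $\{\inj<\epsilon_0\}$ is an annulus or a M\"obius band, forming a tubular neighborhood of a simple closed geodesic. If this geodesic has length $l$, then $\inj=l/2$ along it. Let $K$ be the union of $\{\inj\geq\epsilon_0\}$ and the core geodesics of the M\"obius bands. Then $\Sigma\setminus K$ is a disjoint union of annuli. Since $\Area(\Sigma)=2\pi(\gamma-2)$, only $O(\gamma)$ of the disjoint balls can be centered in $\{\inj\geq\epsilon_0\}$. Each core geodesic contains a bounded number of centers, and $\Sigma$ contains at most $\gamma$ disjoint M\"obius bands. Thus $K$ has the desired property.

Now choose a maximal family of disjoint balls $B(x_j,\rho_j/100)$, with $x_j\in K$ and $\rho_j=\rho(x_j)$. If $x\in K$, then $B(x,\rho(x)/100)$ meets one of them. The Lipschitz bound gives $d(x,x_j)\leq2\rho_j/99$, so the balls $B(x_j,\rho_j/40)$ cover $K$. Let $z_j$ be a rotationally symmetric conformal coordinate about $x_j$, scaled so that
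\[
	\{|z_j|<1\}=B(x_j,\rho_j/40).
\]
At distance $d$ from $x_j$, the modulus $|z_j|$ is proportional to $\tan(d/2)$, $d$ or $\tanh(d/2)$, according to the curvature. In each case $D_j=\{|z_j|<3\}$ lies in the embedded ball $B(x_j,\rho_j/10)$. This proves (2).

If $x\in D_j$, then $\frac{10}{11}\rho(x)\leq\rho_j\leq\frac{10}{9}\rho(x)$, and so $B(x_j,\rho_j/100)\subset B(x,\rho(x)/2)$. These small balls are disjoint, and comparing areas proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $\gamma=0$, inequality \eqref{eq:mainV} is Theorem \ref{thm:sphere}. Let $\gamma\geq1$ and $M=V_+(\Sigma)$. If $M\leq4\gamma$, the right-hand side of \eqref{eq:mainV} is nonpositive for any $C\geq2$. We may thus assume that $\delta=\sqrt{\gamma/M}$ is less than $1/2$.

For $s\in[1,2]$, use the discs from Lemma \ref{lem:discs} to define
\[
	\eta_{s,j}=\min\Big(1,\frac{\big||z_j|-s\big|}{\delta}\Big)\ \text{ on }D_j,\qquad \eta_{s,j}=1\ \text{ elsewhere},
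\]
and let $\eta_s=\min_j\eta_{s,j}$. This Lipschitz function vanishes on each of the circles $\{|z_j|=s\}$. A component of $\{\eta_s>0\}$ therefore either lies in one of the discs $\{|z_j|<s\}$ or is disjoint from all of them, in which case it lies in $\Sigma\setminus K$. Hence $\{\eta_s>0\}$ is planar.

The Dirichlet integral is conformally invariant, and the annulus $\{||z|-s|<\delta\}$ has area at most $8\pi\delta$. It follows that
\begin{align}\label{eq:energy}
	\int_\Sigma|\nabla\eta_s|^2\leq\sum_j\int_\Sigma|\nabla\eta_{s,j}|^2\leq\frac{8\pi N\gamma}{\delta}.
\end{align}
On the other hand, $\eta_s(x)<1$ only if $s$ is within $\delta$ of $|z_j(x)|$ for one of the at most $N$ discs containing $x$. This gives $\int_1^2(1-\eta_s(x)^2)\,ds\leq2N\delta$ for every $x$. By Fubini's theorem we can choose $s$ so that
\begin{align}\label{eq:loss}
	\int_\Sigma(1-\eta_s^2)\,dV_+\leq2N\delta M.
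\end{align}
Substituting \eqref{eq:energy} and \eqref{eq:loss} into Lemma \ref{lem:localize}, we obtain
\[
	8\pi\Mor(V)\geq m(V)-2N\delta M-\frac{8\pi N\gamma}{\delta}=m(V)-(2+8\pi)N\sqrt{\gamma M},
\]
which is \eqref{eq:mainV}.

Finally, let $V$ be the constant $\lambda_k(g)$. Then $\Mor(V)\leq k$ and $m(V)=M=\lambda_k(g)\Area(g)$, so $M\leq8\pi k+C\sqrt{\gamma M}$. This implies $\sqrt M\leq\sqrt{8\pi k}+C\sqrt\gamma$.
\end{proof}

The same bound holds on a compact, connected surface $\Omega$ with smooth boundary, for the Neumann quantity $\mu_k\Area(\Omega)$ and for the Steklov quantity $\sigma_k|\p\Omega|$. Here the eigenvalues are again numbered from zero, and $\gamma$ is the Euler genus of the closed surface obtained by capping the boundary with discs. To see this, apply \eqref{eq:mainV} with $V=\mu_k\mathbf 1_\Omega$ or $V=\sigma_k\delta_{\p\Omega}$. A negative subspace for $Q_V$ restricts injectively to a negative subspace for the corresponding form on $\Omega$, so $\Mor(V)\leq k$.

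\appendix

\section{Example for a torus}\label{app:torus}

On the torus a single cut suffices, and the constants can be computed. Every metric is conformal to a flat one, $\bbR^2/\big(\bbZ(1,0)+\bbZ(a,b)\big)$, with $b\geq\sqrt3/2$. We claim that $M=\lambda_k(g)\Area(g)$ satisfies
\begin{align}\label{eq:torus}
	M\leq8\pi k+\pi\sqrt{M/b}
\end{align}
for every metric $g$ in this conformal class.

This is clear if $M\leq\pi^2/b$. Otherwise $\delta=\frac\pi2\sqrt{b/M}$ is less than $b/2$. For $s\in[0,b]$, let $d_s$ denote the flat distance to the closed geodesic $\{y=s\}$, and set
\[
	\eta_s=\sin\Big(\frac{\pi}{2\delta}\min(d_s,\delta)\Big).
\]
Then $\{\eta_s>0\}$ is an annulus, and
\[
	\int|\nabla\eta_s|^2=\frac{\pi^2}{4\delta},\qquad
	\frac1b\int_0^b\big(1-\eta_s(x)^2\big)\,ds=\frac\delta b\quad\text{for every }x.
\]
Applying Lemma \ref{lem:localize} to the constant potential $\lambda_k(g)$ and averaging over $s$, we find that
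\[
	M-\frac{\delta M}{b}-\frac{\pi^2}{4\delta}\leq8\pi k,
\]
which is \eqref{eq:torus}.

Taking $b=\sqrt3/2$ in \eqref{eq:torus} gives an upper bound for $\Lambda_k(T^2)$. The table compares it with the conjectured value \eqref{eq:KLO}, which is a lower bound, and with the upper bound $16\pi k$ from \cite{KNPP21}. For $k=1$ the conjectured value is known to be correct \cite{N96}.
\[
\begin{array}{l|cccc}
	k & 1 & 2 & 3 & 10\\ \hline
	\text{conjectured value} & 45.59 & 70.72 & 95.85 & 271.78\\
	\text{bound from \eqref{eq:torus}} & 48.69 & 80.57 & 110.96 & 310.85\\
	16\pi k & 50.27 & 100.53 & 150.80 & 502.65
\end{array}
\]
As $k\to\infty$, the ratio of the second row to the first tends to $1$, while that of the third row to the first tends to $2$.

\end{document}
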